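\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Extension of Sobolev fields under linear differential constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

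\begin{document}
\maketitle

\begin{abstract}
We consider fields on a bounded Lipschitz domain that satisfy a homogeneous
constraint $\A u=0$ with constant coefficients, and ask when they can be
continued across the boundary with the same constraint and the same Sobolev
regularity. We show that this is possible on all such domains if and only if
the symbol of $\A$ has constant rank over $\C$. In that case a single linear
operator extends $W^{s,p}$ for all integers $s\ge0$ and all $1\le p\le\infty$.
The construction lifts the constraint to a complex of Cosserat type, which an
algebraic isomorphism relates to the de Rham complex. It applies in particular
to equilibrated symmetric stresses, compatible strains and, in dimension at
least three, transverse traceless tensors.
\end{abstract}

\section{Introduction}

The subject of this paper is the extension of fields that satisfy a linear
differential constraint $\A u=0$, known as $\A$-free fields. Incompressible
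velocities, stresses in equilibrium and compatible strains are all of this
type. Without a constraint, Stein's operator extends every Sobolev space
$W^{s,p}$ from a Lipschitz domain, including $p=1$ and $p=\infty$
\cite{Stein}. It is built from cutoff functions and changes of variables, and
both destroy a general constraint. Constrained extension properties therefore
appear as hypotheses in work on lower semicontinuity \cite{KKKP},
homogenization \cite{DKP} and regularity of minimizers \cite{Schiffer}.

Earlier results mostly concern the de Rham complex. Kato, Mitrea, Ponce and
Taylor extended divergence-free fields for $1<p<\infty$ \cite{KMPT}. The
endpoints were reached by Gmeineder and Schiffer \cite{GSext}, with separate
constructions for $L^1$ and $W^{1,1}$. Hiptmair, Li and Zou adapted Stein's
operator to differential forms \cite{HLZ}, and Licht recently constructed
universal extension operators for the de Rham complex on bounded Lipschitz
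domains \cite{Licht}. Extension theorems are also known when the symbol of $\A$
is injective over $\C$ \cite{GR}, in which case the $\A$-free fields are
polynomials. For some other constraints one can extend a regular potential,
such as those of \cite{AH}, but this route depends on singular integral
estimates that are not available for $p\in\{1,\infty\}$. The case of a general
operator is raised in \cite[Sec.~1.2]{GSext} and described as unresolved in
\cite[Sec.~4.1]{Schiffer}.

We settle it with an idea from the numerical analysis of Cosserat materials.
Boon, Duran and Nordbotten \cite[Sec.~3]{BDN} obtain commuting projections for
the Cosserat complex in the form $\Phi\tilde\pi\Phi^{-1}$. Here $\tilde\pi$ is
a projection for the de Rham complex, and $\Phi$ is an algebraic isomorphism
with polynomial coefficients, taken from \cite{CH} (see also \cite{AFW}). We
conjugate pullbacks instead of projections, and we do so for every constraint
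of constant complex rank.

The contributions of the paper are the following:
\begin{enumerate}
\item If $\A$ has constant rank over $\C$, we show that $\A$-free fields can be
pulled back under arbitrary smooth maps. Averaging these pullbacks gives one
extension operator that preserves the constraint and is bounded on all spaces
$W^{s,p}$, $1\le p\le\infty$. It extends to a neighborhood of the domain, and
there are only finitely many obstructions to an extension to $\R^n$.
\item We show that the rank condition is necessary. This holds for each fixed
pair $(s,p)$, even if the extension is allowed to be nonlinear and the
neighborhood to depend on the field.
\end{enumerate}

Section~\ref{sec2} fixes the notation, explains the link to the Cosserat
equations and states the main theorem. We construct the extension operator in
Section~\ref{sec3} and prove necessity in Section~\ref{sec4}. Neither of these
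two sections uses the other. In Section~\ref{sec5} we check the rank condition
for several constraints.

\section{Notation and problem definition}\label{sec2}

We begin with the function spaces and the two rank conditions, and then
illustrate the construction for symmetric stresses.

\subsection{General notation}

Throughout, $n\ge2$, $s\ge0$ is an integer, and $1\le p\le\infty$. The domain
$\Omega\subset\R^n$ is bounded and Lipschitz, meaning that it is locally the
region on one side of a Lipschitz graph. We write
$\varrho(x)\coloneqq\dist(x,\Omega)$, and $\mathsf B(x,r)$ is the open ball with
center $x$ and radius $r$. The space $C^\infty(\overline\Omega)$ consists of
restrictions of smooth fields on $\R^n$. We denote the exterior derivative by
$\dd$, and the alternating $q$-forms on $\R^n$ by $\Lambda^q$.

The letters $C$ and $N$ denote a generic constant and a generic exponent. They
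may depend on $\A$, $\Omega$ and the number of derivatives involved, but not on
the field, the point $x$ or the parameters $t$, $\tau$ and $\varepsilon$ below.

\subsection{Differential constraints}

Let $\V$ and $\W$ be finite-dimensional real vector spaces with fixed bases,
and let $k\ge1$. We consider
\begin{align}
\A&=A(\partial), & A(\xi)&=\sum_{|\alpha|=k}A_\alpha\xi^\alpha, &
A_\alpha&:\V\to\W\ \text{linear}.
\end{align}
A field $u$ is \emph{$\A$-free} in an open set $U$ if $\A u=0$ in the sense of
distributions. The $\A$-free elements of $W^{s,p}(U;\V)$ form a Banach space
$W^{s,p}_\A(U)$. We distinguish two conditions on the symbol.

\begin{assumption}[Constant complex rank]\label{aC}
The rank of $A(\xi)$ is the same for all $\xi\in\C^n\setminus\{0\}$.
\end{assumption}

\begin{assumption}[Constant real rank]\label{aR}
The rank of $A(\xi)$ is the same for all $\xi\in\R^n\setminus\{0\}$.
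\end{assumption}

Assumption~\ref{aR} is the usual one in the calculus of variations. The
stronger Assumption~\ref{aC} is studied in \cite{GSann,HNR}.

\subsection{Connection to the Cosserat equations}\label{sec2.3}

The Piola transform preserves the divergence-free condition on each row of a
matrix field, but it does not preserve symmetry. The Cosserat equations offer a
remedy. With summation over repeated indices, the balance laws for a stress
$\sigma_{ij}$ and a couple stress $\omega_{ikj}=-\omega_{kij}$ are
\begin{align}\label{cosserat}
\partial_j\sigma_{ij}&=0, & \partial_j\omega_{ikj}&=\sigma_{ik}-\sigma_{ki}.
\end{align}
A symmetric divergence-free $\sigma$ lifts to the solution $(\sigma,0)$. If we
replace $\omega_{ikj}$ by $\omega_{ikj}+x_i\sigma_{kj}-x_k\sigma_{ij}$, then
\eqref{cosserat} becomes a set of uncoupled divergence constraints. Up to
notation, this is the isomorphism used in \cite{BDN}. We may now apply the
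Piola transform of a smooth map $F(x)=x+f(x)$ and undo the change of variables.
The result is another solution of \eqref{cosserat},
\begin{align*}
\tilde\sigma&=(\sigma\circ F)\operatorname{cof}DF, &
\tilde\omega_{ikj}&=f_i\tilde\sigma_{kj}-f_k\tilde\sigma_{ij}.
\end{align*}
Finally, the classical Belinfante--Rosenfeld formula reduces it to the
symmetric divergence-free field
\begin{align*}
\tilde\sigma_{ik}-\tfrac12\partial_j
(\tilde\omega_{ikj}+\tilde\omega_{jik}+\tilde\omega_{jki}).
\end{align*}
This expression contains derivatives of $\sigma$, but each is multiplied by a
component of $f$. An average over displacements $f$ of comparable size will
therefore remove them at no cost. Section~\ref{sec3} follows the same steps for
a general operator: lift, conjugate, reduce and average.

\subsection{Problem definition}

An $\A$-free extension to all of $\R^n$ need not exist. For example, the
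divergence-free field $x/|x|^n$ on a spherical shell has nonzero flux out of
the cavity. As in \cite{GSext}, we therefore extend to a neighborhood.

\begin{definition}[Extension property]\label{defext}
The domain $\Omega$ has the \emph{$(s,p)$-extension property} if every
$u\in W^{s,p}_\A(\Omega)$ is the restriction of an element of $W^{s,p}_\A(U)$,
for some open set $U\supset\overline\Omega$ that may depend on $u$.
\end{definition}

\begin{theorem}[Characterization]\label{main}
The following statements are equivalent:
\begin{enumerate}[label=\arabic*)]
\item Assumption~\ref{aC} holds.
\item For every bounded Lipschitz domain $\Omega$ there are an open set
$\Omega'\supset\overline\Omega$ and a linear operator $E$ with $Eu=u$ in
$\Omega$, which is bounded from $W^{s,p}(\Omega;\V)$ to $W^{s,p}(\Omega';\V)$
for all $(s,p)$ and maps $\A$-free fields to $\A$-free fields.
\item For some $(s,p)$, every bounded Lipschitz domain has the
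$(s,p)$-extension property.
\end{enumerate}
Under Assumption~\ref{aR}, they are also equivalent to:
\begin{enumerate}[label=\arabic*),start=4]
\item For some $(s,p)$, the unit ball has the $(s,p)$-extension property.
\end{enumerate}
\end{theorem}

Clearly 2) implies 3) and 4). That 1) implies 2) is part of
Theorem~\ref{thmE}, and the remaining implications are Theorem~\ref{thmN}.

\section{Extension by conjugated pullbacks}\label{sec3}

Assumption~\ref{aC} is in force throughout this section.

\subsection{A complex of Cosserat type}

We first need a sequence of potentials for $\A$. Results of this kind are known
\cite{Raita,GSann,HNR}, and we prove the version that we use. Set
$\V_{-1}=\W$, $\V_0=\V$ and $B_0=A$.

\begin{lemma}[Polynomial potentials]\label{lempot}
There are an integer $m\ge0$ and, for $1\le j\le n$, finite-dimensional spaces
$\V_j$ and real matrix polynomials $B_j(\xi):\V_j\to\V_{j-1}$, homogeneous of
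degree $k_j\ge1$, such that:
\begin{enumerate}[label=\arabic*)]
\item $B_{j-1}B_j=0$.
\item If a homogeneous $\V_{j-1}$-valued polynomial $w$ of degree at least $m$
satisfies $B_{j-1}(\partial)w=0$, then $w=B_j(\partial)w'$ for a homogeneous
polynomial $w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to construct $B=B_1$ with constant complex rank, since the argument
can then be repeated.

1) Let $l$ be the rank of $A$. For a set $I$ of $l$ rows and a set
$J=\{j_0<\dots<j_l\}$ of $l+1$ columns, define
\begin{align*}
c_{I,J}(\xi)\coloneqq\sum_{i=0}^l(-1)^i
\det A_{I,J\setminus\{j_i\}}(\xi)\,e_{j_i}.
\end{align*}
Up to sign, each entry of $Ac_{I,J}$ is a minor of order $l+1$ or a determinant
with a repeated row. Thus $Ac_{I,J}=0$. For $\xi\in\C^n\setminus\{0\}$, some
minor $\det A_{I,J_0}(\xi)$ of order $l$ is nonzero. The vectors
$c_{I,J_0\cup\{j\}}(\xi)$ with $j\notin J_0$ are then independent, and hence
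span $\ker A(\xi)$. Let the columns of $B$ be all the vectors
$\xi_ic_{I,J}(\xi)$, with $\V_1=\{0\}$ if there are none. Then $B$ has degree
$lk+1$, and the range of $B(\xi)$ is $\ker A(\xi)$ for all complex $\xi\ne0$.
In particular, $B$ has constant complex rank.

2) Let $Z$ be the $\C[\xi]$-module of polynomial row vectors $\ell$ with
$\ell B=0$, and let $Z'\subset Z$ consist of the rows $\ell'A$. Fix
$\xi_0\in\C^n\setminus\{0\}$. Since the range of $B(\xi_0)$ is $\ker A(\xi_0)$,
there are constant matrices $G$ and $H$ such that $M\coloneqq BG+HA$ satisfies
$M(\xi_0)=I$. For $\ell\in Z$ we have $\ell M=\ell HA\in Z'$, and so
$\ell M^i\in Z'$ for all $i\ge1$. The Cayley--Hamilton theorem gives
$(\det M)\ell\in Z'$. Hence the annihilator of $Z/Z'$ has no zero outside the
origin, and by the Nullstellensatz it contains all monomials of sufficiently
high degree. As $Z/Z'$ is graded and finitely generated, $Z$ and $Z'$ agree in
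all degrees from some $m$ on.

The pairing $(\ell,w)\mapsto\ell(\partial)w$ between homogeneous rows and
homogeneous $\V$-valued polynomials of the same degree is nondegenerate. In
each degree, the rows that annihilate the range of $B(\partial)$ are those in
$Z$. In degree at least $m$ they lie in $Z'$, and so they annihilate every
$\A$-free $w$. Such a $w$ is therefore in the range of $B(\partial)$, and we
take the real part of a preimage.
\end{proof}

By Lemma~\ref{lempot}, we can fix linear maps $R_j$ from $\V_{j-1}$-valued to
$\V_j$-valued polynomials that raise the degree of homogeneity by $k_j$ and
satisfy
\begin{align}\label{Rj}
B_j(\partial)R_jw=w\quad\text{if $B_{j-1}(\partial)w=0$ and $w$ has no terms of
degree below $m$.}
\end{align}
For all other integers $j$ we let $\V_j=\{0\}$ and $B_j=0$. We also set
\begin{align*}
\kappa_q\coloneqq k_1+\dots+k_q-q\ge0,\qquad 0\le q\le n.
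\end{align*}

The role of the couple stress is now taken by polynomials in an auxiliary
variable $y\in\R^n$. For an open set $U$, let $\X_j(U)$ be the space of tuples
$\omega=(\omega^0,\dots,\omega^n)$, where $\omega^q(x,y)$ is a polynomial in $y$
whose coefficients are smooth $\V_{j+q}$-valued $q$-forms in $x\in U$. With
$\tilde\dd\coloneqq\sum_i\dd x_i\wedge(\partial_{x_i}-\partial_{y_i})$ and
$\omega^{-1}=0$, define $\cS,\cD:\X_j(U)\to\X_{j-1}(U)$ by
\begin{subequations}
\begin{align}
(\cS\omega)^q&\coloneqq\tilde\dd\omega^{q-1}+(-1)^qB_{j+q}(\partial_y)\omega^q,\\
(\cD\omega)^q&\coloneqq\dd\omega^{q-1}+(-1)^qB_{j+q}(\partial_y)\omega^q.
\end{align}
\end{subequations}
Here $\dd$ acts in $x$. Both operators square to zero. The automorphism
$(\Phi\omega)(x,y)\coloneqq\omega(x,x+y)$ acts on the coefficients of $\omega$
by multiplication with polynomials in $x$, and the chain rule gives
\begin{align}\label{conj}
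\cS=\Phi\cD\Phi^{-1}.
\end{align}
This is the counterpart of the conjugation identity in \cite{BDN}. The operator
$\tilde\dd$ is Spencer's operator on jets \cite{Spencer}. Related equivalences
with twisted de Rham complexes are known for Bernstein--Gelfand--Gelfand
complexes \cite{AH,CH} and for operators of finite type \cite{Khavkine}. The
next two lemmas pass from $\A$-free fields to the kernel of $\cS$ and back.

\begin{lemma}[Lifting]\label{lemL}
Define $L:C^\infty(U;\V)\to\X_0(U)$ by
\begin{align*}
(Lu)^0&\coloneqq\sum_{|\alpha|\le m}\frac{y^\alpha}{\alpha!}\partial^\alpha u(x), &
(Lu)^q&\coloneqq(-1)^{q-1}R_q\tilde\dd(Lu)^{q-1},\quad 1\le q\le n,
\end{align*}
where $R_q$ acts in $y$. Then:
\begin{enumerate}[label=\arabic*)]
\item $(Lu)^q$ is a finite sum of terms
$y^\beta c_{\alpha\beta}\partial^\alpha u(x)$ with constant $c_{\alpha\beta}$
and $|\beta|-|\alpha|=\kappa_q$. For $q\ge1$, only terms with $|\alpha|>m$
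occur.
\item If $\A u=0$, then $\cS Lu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The lower-order terms in $\tilde\dd(Lu)^0$ cancel, which leaves
\begin{align*}
\tilde\dd(Lu)^0=\sum_i\sum_{|\alpha|=m}\frac{y^\alpha}{\alpha!}
\partial_i\partial^\alpha u\,\dd x_i.
\end{align*}
The operator $\tilde\dd$ lowers $|\beta|-|\alpha|$ by one, and $R_q$ raises it
by $k_q$. Neither lowers $|\alpha|$, so the claim follows by induction.

2) Let $\omega=Lu$. Taylor polynomials of $\A$-free fields are $\A$-free, so
$(\cS\omega)^0=0$. Suppose that $(\cS\omega)^{q-1}=0$. Applying $\tilde\dd$
shows that $B_{q-1}(\partial_y)\tilde\dd\omega^{q-1}=0$. By the proof of 1),
each term of $\tilde\dd\omega^{q-1}$ has $|\alpha|>m$ and
$|\beta|=|\alpha|+\kappa_{q-1}-1\ge m$. Thus \eqref{Rj} gives
$B_q(\partial_y)\omega^q=(-1)^{q-1}\tilde\dd\omega^{q-1}$, that is,
$(\cS\omega)^q=0$.
\end{proof}

\begin{lemma}[Reduction]\label{lemP}
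There are matrix polynomials $P^q(\xi,\eta):\Lambda^q\otimes\V_q\to\V$,
homogeneous of degree $\kappa_q$ and with $P^0=I$, such that the operator
\begin{align*}
P\omega\coloneqq\sum_{q=0}^nP^q(\partial_x-\partial_y,\partial_y)\,
\omega^q\Big|_{y=0},\qquad\omega\in\X_0(U),
\end{align*}
satisfies $PL=I$, and $\A P\omega=0$ whenever $\cS\omega=0$.
\end{lemma}

\begin{proof}
Let $\xi$ and $\eta$ stand for $\partial_x-\partial_y$ and $\partial_y$. On the
component $\Lambda^q\otimes\V_{j+q}$ of $\X_j$, the symbol of $\cS$ is
$S_j=(\xi\wedge)+(-1)^qB_{j+q}(\eta)$. For $j=n,\dots,-1$ we construct matrix
polynomials $P_j$ with components $P_j^q:\Lambda^q\otimes\V_{j+q}\to\V_j$,
homogeneous of degree $k_{j+1}+\dots+k_{j+q}-q$ (where $k_0=k$), such that
$P_j^0=I$ and
\begin{align}\label{chain}
B_j(\xi+\eta)P_j=P_{j-1}S_j,\qquad 0\le j\le n.
\end{align}

We start from $P_n=I$. Given $P_j$, set $X\coloneqq B_j(\xi+\eta)P_j$. Then
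$XS_{j+1}=0$. For $j=n$ this is trivial, and otherwise it follows from
\eqref{chain} for $j+1$ and $B_jB_{j+1}=0$. In components,
\begin{align}\label{Xq}
X^q(\xi\wedge)=(-1)^qX^{q-1}B_{j+q}(\eta),\qquad q\ge1.
\end{align}
Writing $Y=P_{j-1}$, we have to solve
\begin{align}\label{Yq}
Y^{q+1}(\xi\wedge)=Z^q\coloneqq X^q-(-1)^qY^qB_{j+q}(\eta),\qquad 0\le q\le n,
\end{align}
with $Y^0=I$. We use the exactness of the Koszul complex of $\xi_1,\dots,\xi_n$
over $\R[\xi,\eta]$ \cite[Ch.~17]{Eisenbud}. It states that \eqref{Yq} has a
polynomial solution $Y^{q+1}$ provided that $Z^0$ vanishes at $\xi=0$ (for
$q=0$), or that $Z^q(\xi\wedge)=0$ (for $q\ge1$). For $q=n$, the conclusion
reads $Z^n=0$. The first condition holds, since $Z^0=B_j(\xi+\eta)-B_j(\eta)$.
If \eqref{Yq} has been solved for $q-1$, then \eqref{Xq} gives
\begin{align*}
Z^q(\xi\wedge)=(-1)^q\big(X^{q-1}-Z^{q-1}\big)B_{j+q}(\eta)
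=-Y^{q-1}B_{j+q-1}(\eta)B_{j+q}(\eta)=0.
\end{align*}
Thus \eqref{Yq} can be solved for each $q$ in turn. As $Z^q$ is homogeneous of
degree $k_j+\dots+k_{j+q}-q$, we may take $Y^{q+1}$ homogeneous of one degree
less. This completes the induction.

Let $P^q\coloneqq P_0^q$. Since $\xi+\eta$ stands for $\partial_x$, equation
\eqref{chain} with $j=0$ shows that $\cS\omega=0$ implies $\A P\omega=0$.
Finally, by Lemma~\ref{lemL}, applying $P^q$ to $(Lu)^q$ produces only terms
with $|\beta|=|\alpha|$. For $q\ge1$ these have $|\alpha|>m$, so they vanish at
$y=0$. Hence $PLu=(Lu)^0|_{y=0}=u$.
\end{proof}

\subsection{Conjugated pullbacks}

The following definition records the balance between displacements and
derivatives that we saw in Section~\ref{sec2.3}.

\begin{definition}[Substitution]\label{defsub}
A \emph{substitution of weight} $\kappa\in\mathbb Z$ is a rule
\begin{align*}
T[f]u(x)=\sum_\alpha g_\alpha[f](x)\,(\partial^\alpha u)(x+f(x)),
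\end{align*}
defined for smooth $f:U\to\R^n$ and fields $u$ that are smooth near the points
$x+f(x)$. The sum is finite, and each $g_\alpha[f]$ is a fixed linear
combination, with constant matrix coefficients, of products
\begin{align*}
\partial^{\gamma_1}f_{i_1}\cdots\partial^{\gamma_l}f_{i_l},\qquad l\ge0,\qquad
\sum_{j=1}^l(1-|\gamma_j|)=|\alpha|+\kappa.
\end{align*}
We call $T$ \emph{normalized} if it has weight zero and $T[0]=I$.
\end{definition}

In other words, $\partial^\gamma f_i$ has weight $1-|\gamma|$ and
$(\partial^\alpha u)(x+f)$ has weight $-|\alpha|$. By the chain rule, a
derivative in $x$ lowers the weight of a substitution by one.

\begin{theorem}[Commuting pullbacks]\label{thmT}
There are normalized substitutions $T$ and $T'$, acting on $\V$-valued and
$\W$-valued fields respectively, such that
\begin{align}\label{commT}
\A\,T[f]u=T'[f]\,\A u\qquad\text{for all smooth $f$ and $u$.}
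\end{align}
\end{theorem}

\begin{proof}
Let $F(x)=x+f(x)$, and let $F^*$ be the pullback of forms in $x$, with $y$ held
fixed. We define
\begin{align}\label{defT}
T[f]\coloneqq P\,\Phi F^*\Phi^{-1}L.
\end{align}
Then $T[0]=PL=I$. The pullback commutes with $\dd$ and with $\partial_y$, and
thus with $\cD$. By \eqref{conj}, $\Phi F^*\Phi^{-1}$ commutes with $\cS$.
Lemmas~\ref{lemL} and~\ref{lemP} now give
\begin{align}\label{free}
\A u=0\quad\Longrightarrow\quad\A\,T[f]u=0.
\end{align}

To compute the weight, note that
\begin{align*}
(\Phi F^*\Phi^{-1}\omega)^q(x,y)=(I+Df(x))^*\,\omega^q\big(F(x),y-f(x)\big),
\end{align*}
where $(I+Df)^*$ is the induced map on $\Lambda^q$. Assign the weight one to
each $y_i$. For $\omega=Lu$, every term on the right has weight $\kappa_q$ by
Lemma~\ref{lemL}. Each derivative in $x$ or $y$ lowers the weight by one, and
$P^q$ is homogeneous of degree $\kappa_q$. Hence $T$ is a substitution of
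weight zero.

It remains to find $T'$. We know that
$\A\,T[f]u=\sum_\alpha h_\alpha[f]\,(\partial^\alpha u)\circ F$ is a
substitution of weight $-k$. Choose a linear map $R_0$ from $\W$-valued to
$\V$-valued polynomials that raises the degree of homogeneity by $k$ and
satisfies $\A R_0\A=\A$. Fix $x$, and let $u_i$ be the homogeneous term of
degree $i$ in the Taylor expansion of $u$ at $F(x)$. The polynomial
$(u_i-R_0\A u_i)(\,\cdot-F(x))$ is $\A$-free. Applying \eqref{free} to it, and
summing over $i$, we find
\begin{align*}
\A\,T[f]u(x)=\sum_\alpha h_\alpha[f](x)\,\partial^\alpha u_{|\alpha|}
=\sum_\alpha h_\alpha[f](x)\,\partial^\alpha R_0\A u_{|\alpha|}.
\end{align*}
The constant $\partial^\alpha R_0\A u_{|\alpha|}$ vanishes if $|\alpha|<k$.
Otherwise it is a fixed linear function of the values
$(\partial^\beta\A u)(F(x))$ with $|\beta|=|\alpha|-k$. The right-hand side is
therefore $T''[f]\A u(x)$ for a substitution $T''$ of weight zero. By
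Definition~\ref{defsub}, $T''[0]$ is a constant matrix $\Pi$, and the case
$f=0$ shows that $\Pi\A=\A$. Thus
$T'[f]w\coloneqq T''[f]w+(I-\Pi)\,w\circ F$ is normalized and satisfies
\eqref{commT}.
\end{proof}

\subsection{The extension operator}

We now average over maps that send a neighborhood of $\Omega$ into $\Omega$.
Shifting along a transversal vector field is the device used for commuting
mollifiers in \cite{EG}.

\begin{lemma}[Inward shift]\label{lemnu}
There are $\nu\in C_c^\infty(\R^n;\R^n)$ and $r_0\in(0,1]$ such that
\begin{align*}
\mathsf B(x+r\nu(x),2r)\subset\Omega\qquad\text{whenever $0<r\le r_0$ and
$\varrho(x)\le r$.}
\end{align*}
\end{lemma}

\begin{proof}
We can cover $\overline\Omega$ by finitely many open sets $O_i$, with vectors
$\nu_i$, such that $x+r(\nu_i+b)\in\overline\Omega$ for
$x\in\overline\Omega\cap O_i$, $|b|\le4$ and $r\ge0$ below a fixed bound. In a
graph chart, $\nu_i$ is a long inward vector along the axis. For one interior
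set we take $\nu_i=0$. Let $\chi_i\in C_c^\infty(O_i)$ be nonnegative with sum
one on $\overline\Omega$, and set $\nu=\sum_i\chi_i\nu_i$.

For $x\in\overline\Omega$, the displacement $r(\nu(x)+b)$ is the sum of the
steps $r\chi_i(x)(\nu_i+b)$. If $r_0$ is small, all intermediate points lie in
every $O_i$ with $\chi_i(x)\ne0$, so each step ends in $\overline\Omega$. Thus
$\mathsf B(x+r\nu(x),4r)$ lies in the interior of $\overline\Omega$, which is
$\Omega$. If $\varrho(x)\le r$, we compare $x$ with a nearest point of
$\overline\Omega$. The center of the ball then moves by at most
$r+r^2\|D\nu\|_\infty\le2r$.
\end{proof}

We write $K(x,r)\coloneqq\mathsf B(x+r\nu(x),r)$, and we allow the radius to
vary. Let $\tau\ge1$, and let $r>0$ be a smooth function on an open set with
\begin{align}\label{scale}
\varrho\le r&\le r_0, &
|\partial^\gamma r|&\le C_\gamma\tau^{|\gamma|}r^{1-|\gamma|}
\quad\text{for all }\gamma.
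\end{align}
Fix $\phi\in C_c^\infty(\mathsf B(0,1))$ with integral one. For a normalized
substitution $T$, define
\begin{align}
\pi_ru\coloneqq\int\phi(b)\,T[r(\nu+b)]u\,db.
\end{align}

\begin{lemma}[Averaging]\label{lempi}
The operator $\pi_r$ has a smooth kernel in $(x,z)$, supported where
$z\in K(x,r(x))$. It is therefore defined on $L^1(\Omega)$, and
\begin{align}\label{pibound}
|\partial^\gamma\pi_ru(x)|\le C\tau^Nr(x)^{-|\gamma|-n}\|u\|_{L^1(K(x,r(x)))}.
\end{align}
\end{lemma}

\begin{proof}
Let $f=r(\nu+b)$ with $|b|\le1$. Since $r\le1\le\tau$, we have
$|\partial^\beta f|\le C\tau^{|\beta|}r^{1-|\beta|}$. The substitution
$\partial^\gamma T$ has weight $-|\gamma|$. Its coefficients $g_\alpha[f]$ are
thus polynomials in $b$ which, together with their derivatives in $b$, are
bounded by $C\tau^Nr^{|\alpha|-|\gamma|}$. Moreover,
$(\partial^\alpha u)(x+f)=r^{-|\alpha|}\partial_b^\alpha\,[u(x+f)]$.
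Integration by parts in $b$ gives
\begin{align*}
\partial^\gamma\pi_ru(x)=\sum_\alpha(-r)^{-|\alpha|}\int
\partial_b^\alpha\big(\phi\,g_\alpha[f]\big)\,u(x+r\nu+rb)\,db.
\end{align*}
The change of variables $z=x+r\nu+rb$ proves both claims.
\end{proof}

We take two ingredients from Stein \cite[Ch.~VI, Secs.~2.1 and 3.2]{Stein}. The
first is a regularized distance $\delta\in C^\infty(\R^n\setminus\overline\Omega)$
with $\varrho\le\delta\le C\varrho$ and
$|\partial^\gamma\delta|\le C\delta^{1-|\gamma|}$. The second is a continuous
function $\psi$ on $[1,\infty)$ that decays faster than every power and
satisfies
\begin{align}\label{moments}
\int_1^\infty\psi(t)\,dt&=1, & \int_1^\infty t^j\psi(t)\,dt&=0\quad(j=1,2,\dots).
\end{align}
Stein treats bounded domains with a partition of unity, which would violate the
constraint. We cap the length of the shift instead. Let $\vartheta$ be smooth
and nondecreasing, with $\vartheta(r)=r$ for $r\le r_0/2$, $\vartheta(r)\le r$
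everywhere, and $\vartheta$ constant on $[r_0,\infty)$. Set
\begin{align*}
\Omega'&\coloneqq\{\varrho<r_0/2\}, &
\Sigma&\coloneqq\Omega'\setminus\overline\Omega, &
r_t&\coloneqq\vartheta(t\delta)\quad(t\ge1).
\end{align*}
On $\Sigma$ we have $\varrho\le r_t\le\min(r_0,t\delta)$. The derivatives of
$\vartheta$ vanish at $t\delta$ unless $t\delta\le r_0$, in which case
$t\delta\le2r_t$. Hence
$|\partial^\gamma r_t|\le Cr_t\delta^{-|\gamma|}\le Ct^{|\gamma|}r_t^{1-|\gamma|}$,
and \eqref{scale} holds with $\tau=t$. We define
\begin{align}\label{defE}
E_Tu&\coloneqq u\quad\text{in }\overline\Omega, &
E_Tu&\coloneqq\int_1^\infty\psi(t)\,\pi_{r_t}u\,dt\quad\text{in }\Sigma.
\end{align}

\begin{lemma}[Sobolev bounds]\label{lemE}
Let $T$ be a normalized substitution. Then:
\begin{enumerate}[label=\arabic*)]
\item For $u\in L^1(\Omega)$, the field $E_Tu$ is smooth in $\Sigma$, with
$|\partial^\gamma E_Tu|\le C\varrho^{-|\gamma|-n}\|u\|_{L^1(\Omega)}$.
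\item $E_T$ maps $C^\infty(\overline\Omega)$ into $C^\infty(\Omega')$.
\item $E_T$ is bounded from $W^{s,p}(\Omega)$ to $W^{s,p}(\Omega')$ for all
$(s,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $E=E_T$. For $x\in\Sigma$, let $K_t(x)$ be the union of the balls
$K(x,r)$ with $\varrho(x)\le r\le r_t(x)$. This set is convex, since center and
radius are affine in $r$. By Lemma~\ref{lemnu} it lies in $\Omega$, and
\begin{align}\label{geom}
\varrho(x)\le\dist(z,\partial\Omega)\le|z-x|\le Ct\varrho(x)
\qquad\text{for }z\in K_t(x).
\end{align}

1) By \eqref{pibound} and the decay of $\psi$, we may differentiate under the
integral in \eqref{defE}. The claim follows from the resulting bound
\begin{align}\label{basic}
|\partial^\gamma Eu(x)|\le C\varrho(x)^{-|\gamma|-n}
\int_1^\infty|\psi(t)|\,t^N\|u\|_{L^1(K_t(x))}\,dt.
\end{align}

2) We first show that $E$ almost reproduces polynomials. Let $w$ be a
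polynomial of a fixed maximal degree, and let $\|w\|=\sup_{\Omega'}|w|$. We
claim that for every $\gamma$ and every $M\ge0$,
\begin{align}\label{poly}
|\partial^\gamma(Ew-w)(x)|\le C_M\,\varrho(x)^M\|w\|,\qquad x\in\Sigma.
\end{align}
Since $w$ is defined on $\R^n$, we can form the average without the cap,
\begin{align*}
w_t\coloneqq\int\phi(b)\,T[t\delta(\nu+b)]w\,db.
\end{align*}
This is a polynomial in $t$ with constant term $T[0]w=w$. By \eqref{moments},
\begin{align*}
Ew-w=\int_1^\infty\psi(t)\,(\pi_{r_t}w-w_t)\,dt.
\end{align*}
If $t<r_0/(2\delta(x))$, the integrand vanishes near $x$. For all $t\ge1$, the
derivatives $\partial^\gamma\pi_{r_t}w(x)$ and $\partial^\gamma w_t(x)$ are
bounded by $Ct^N\varrho(x)^{-N}\|w\|$. The rapid decay of $\psi$ now gives
\eqref{poly}.

Let $u\in C^\infty(\R^n)$ and $x\in\Sigma$, and let $w$ be the Taylor
polynomial of $u$ of degree $|\gamma|$ at $x$. By \eqref{geom},
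$\|u-w\|_{L^1(K_t(x))}\le C_u(t\varrho(x))^{|\gamma|+1+n}$. We apply
\eqref{basic} to $u-w$ and \eqref{poly} to $w$. Since
$\partial^\gamma w(x)=\partial^\gamma u(x)$, this yields
\begin{align*}
|\partial^\gamma(Eu-u)(x)|\le C_u\,\varrho(x).
\end{align*}
Thus $Eu-u$ vanishes on $\overline\Omega$ and is smooth in $\Sigma$, and all its
derivatives tend to zero at $\partial\Omega$. By the mean value theorem and
induction on the order, it is smooth in $\Omega'$.

3) Let $u\in W^{s,p}(\Omega)$ and $x\in\Sigma$. If $s=0$, let $w=0$. Otherwise,
let $w$ be the Taylor polynomial of $u$ of degree $s-1$, averaged over the ball
$K(x,\varrho(x))$. Then $\|w\|\le C\varrho(x)^{-n-s}\|u\|_{L^1(\Omega)}$. On a
convex set $K\subset\Omega$ that contains this ball, the integral form of the
remainder \cite[Secs.~4.1--4.3]{BS} gives
\begin{align*}
\|u-w\|_{L^1(K)}\le C\Big(\frac{\diam K}{\varrho(x)}\Big)^n(\diam K)^s\,
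\|D^su\|_{L^1(K)}.
\end{align*}
We take $K=K_t(x)$, and again apply \eqref{basic} to $u-w$ and \eqref{poly} to
$w$. Since $D^sw=0$, we obtain
\begin{align}\label{pointwise}
|D^sEu(x)|\le C\|u\|_{L^1(\Omega)}+C\int_1^\infty|\psi(t)|\,t^N
\Big(\varrho(x)^{-n}\int_{K_t(x)}|D^su(z)|\,dz\Big)dt.
\end{align}
Consider the kernel $\varrho(x)^{-n}\mathbf 1_{K_t(x)}(z)$. By \eqref{geom},
its integral in $z$ is at most $Ct^n$. For fixed $z$, with
$e=\dist(z,\partial\Omega)$, it is nonzero only if $|x-z|\le Cte$ and
$\varrho(x)\ge e/(Ct)$. Its integral in $x$ is therefore at most $Ct^{2n}$. By
Schur's test, the kernel defines an operator from $L^p(\Omega)$ to
$L^p(\Sigma)$ of norm at most $Ct^{2n}$, for all $1\le p\le\infty$. Using
\eqref{pointwise} for each order up to $s$, we conclude that
\begin{align}\label{collar}
\|Eu\|_{W^{s,p}(\Sigma)}\le C\|u\|_{W^{s,p}(\Omega)}.
\end{align}

The boundary $\partial\Omega$ has measure zero, and $C^\infty(\overline\Omega)$
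is dense in $W^{s,1}(\Omega)$. Thus 2) and \eqref{collar} show that $E$ maps
$W^{s,1}(\Omega)$ into $W^{s,1}(\Omega')$. For
$u\in W^{s,p}(\Omega)\subset W^{s,1}(\Omega)$, the weak derivatives of $Eu$ are
therefore given piecewise on $\Omega$ and $\Sigma$, and \eqref{collar} proves
the claim for every $p$.
\end{proof}

\begin{theorem}[Commuting extension]\label{thmE}
Let $T$ and $T'$ be as in Theorem~\ref{thmT}, and set $E=E_T$ and $E'=E_{T'}$.
Then:
\begin{enumerate}[label=\arabic*)]
\item $E$ and $E'$ are extension operators, bounded from $W^{s,p}(\Omega)$ to
$W^{s,p}(\Omega')$ for all $(s,p)$.
\item If $u\in L^1(\Omega;\V)$ and $\A u\in L^1(\Omega;\W)$, then
\begin{align}\label{commE}
\A Eu=E'\A u\qquad\text{in the sense of distributions on }\Omega'.
\end{align}
In particular, $E$ maps $W^{s,p}_\A(\Omega)$ into $W^{s,p}_\A(\Omega')$.
\end{enumerate}
\end{theorem}

\begin{proof}
1) This is Lemma~\ref{lemE}.

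2) Let $\pi_r$ and $\pi_r'$ be the averages of $T$ and $T'$. Integrating
\eqref{commT} in $b$ gives
\begin{align}\label{commpi}
\A\pi_ru=\pi_r'\A u
\end{align}
for smooth $u$. Locally in $x$, both kernels are smooth and supported in a
compact subset of $\Omega$. By mollification, \eqref{commpi} therefore holds
whenever $u$ and $\A u$ are integrable.

If $u\in C^\infty(\overline\Omega)$, then \eqref{commE} holds in $\Omega$ by
definition and in $\Sigma$ by \eqref{commpi}. Both sides are smooth by
Lemma~\ref{lemE}, so it holds in $\Omega'$.

For general $u$, we use a constant radius $r=\varepsilon\le r_0$, which
satisfies \eqref{scale} on $\{\varrho<\varepsilon\}$ with $\tau=1$. Thus
$\pi_\varepsilon u\in C^\infty(\overline\Omega)$. Since
$K(x,\varepsilon)\subset\Omega\cap\mathsf B(x,C\varepsilon)$, the bound
\eqref{pibound} shows that $\pi_\varepsilon$ and $\pi_\varepsilon'$ are
uniformly bounded on $L^1(\Omega)$. On $C^\infty(\overline\Omega)$ they converge
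to $T[0]=I$ and $T'[0]=I$ as $\varepsilon\to0$, and by density they converge
strongly on $L^1(\Omega)$. By \eqref{commpi}, we have $\pi_\varepsilon u\to u$
and $\A\pi_\varepsilon u\to\A u$ in $L^1(\Omega)$. We apply \eqref{commE} to
$\pi_\varepsilon u$ and pass to the limit, using the $L^1$ bounds for $E$ and
$E'$.
\end{proof}

\subsection{Extension to the whole space}

Fix $\chi\in C_c^\infty(\Omega')$ with $\chi=1$ near $\overline\Omega$. The
graph space $W^{\A,p}\coloneqq\{u\in L^p:\A u\in L^p\}$ need not be closed under
multiplication by $\chi$ when $k\ge2$. This causes no difficulty here, because
$Eu$ is smooth where $\chi$ varies.

\begin{corollary}[Graph spaces]\label{corgraph}
For $1\le p\le\infty$, the map $u\mapsto\chi Eu$ is a bounded extension
operator from $W^{\A,p}(\Omega)$ to $W^{\A,p}(\R^n)$. For $p<\infty$, the space
$C^\infty(\overline\Omega)$ is dense in $W^{\A,p}(\Omega)$.
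\end{corollary}

\begin{proof}
By \eqref{commE}, $\A(\chi Eu)=\chi E'\A u+[\A,\chi]Eu$. The commutator is
supported in a compact subset of $\Sigma$, where Lemma~\ref{lemE} bounds it by
$C\|u\|_{L^1(\Omega)}$. Density follows by mollifying $\chi Eu$.
\end{proof}

The cutoff does not preserve the constraint. A second use of \eqref{conj} shows
that the defect can be removed, subject to finitely many conditions.

\begin{corollary}[Finitely many obstructions]\label{corglobal}
For every $(s,p)$, the restrictions of elements of $W^{s,p}_\A(\R^n)$ form a
closed subspace of finite codimension in $W^{s,p}_\A(\Omega)$. This subspace
has a bounded linear extension operator into $W^{s,p}_\A(\R^n)$.
\end{corollary}

\begin{proof}
By mollification, Lemmas~\ref{lemL} and~\ref{lemP} also hold for distributions.
For $u\in W^{s,p}_\A(\Omega)$, let $\omega=\Phi^{-1}LEu$. Then $\cD\omega=0$ in
$\Omega'$, the coefficients of $\omega$ are smooth in $\Sigma$, and its degree
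in $y$ is bounded by a number $M$ independent of $u$. Let $U\subset\Sigma$ be a
finite union of open balls that contains the support of $\dd\chi$. Then
$\cD(\chi\omega)=\dd\chi\wedge\omega$ is smooth, $\cD$-closed and compactly
supported in $U$.

The compactly supported elements of the spaces $\X_j(U)$ of degree at most $M$
in $y$ form a complex under $\cD$. It is the tensor product of the compactly
supported de Rham complex of $U$ with a finite-dimensional complex. The first
factor has finite-dimensional cohomology, since $U$ has a finite cover by
convex open sets \cite[Sec.~5]{BT}. By the K\"unneth formula, so does the
product. Hence, for $u$ in a subspace of finite codimension, we have
$\cD(\chi\omega)=\cD\omega'$ with $\omega'\in\X_0(U)$ compactly supported. The
field $v=P\Phi(\chi\omega-\omega')$ is then $\A$-free in $\R^n$, and it equals
$PLEu=Eu$ near $\overline\Omega$. Thus $w=\chi Eu-v$ lies in
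$C_c^\infty(\Sigma;\V)$ and satisfies
\begin{align}\label{corrector}
\A w=\A(\chi Eu)\qquad\text{in }\R^n.
\end{align}

Now consider the Banach space of pairs
$(u,w)\in W^{s,p}_\A(\Omega)\times H_0^{s+n}(\Sigma;\V)$ that satisfy
\eqref{corrector}, with $w$ extended by zero and orthogonal to all solutions of
the homogeneous equation in $H_0^{s+n}(\Sigma;\V)$. The map $(u,w)\mapsto u$ is
bounded and injective, and its range $Y$ has finite codimension. By the open
mapping theorem, $Y$ is closed and $w$ is a bounded linear function of
$u\in Y$. By the Sobolev embedding, $u\mapsto\chi Eu-w$ is a bounded extension
operator from $Y$ to $W^{s,p}_\A(\R^n)$. The space of all restrictions is the
direct sum of $Y$ and a finite-dimensional space, on which we extend a basis.
\end{proof}

\section{Necessity of the rank condition}\label{sec4}

We now drop Assumption~\ref{aC}. A loss of rank forces a scalar equation on a
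plane, and we show by rescaling that this equation prevents extension. As $\A$
is real, we may work with complex-valued fields and extend real and imaginary
parts separately. We write $x=(x',x'')$ with $x'=(x_1,x_2)$, and
$Q=(-1,1)^{n-2}$. For $n=2$, the variable $x''$ and the factor $Q$ are absent.

\begin{lemma}[Uniformity]\label{lemU}
If $\Omega$ has the $(s,p)$-extension property, then there are an open set
$\Omega'\supset\overline\Omega$ and a constant $C$ such that every
$u\in W^{s,p}_\A(\Omega)$ has an extension $\tilde u\in W^{s,p}_\A(\Omega')$
with $\|\tilde u\|_{W^{s,p}(\Omega')}\le C\|u\|_{W^{s,p}(\Omega)}$.
\end{lemma}

\begin{proof}
The ranges of the restriction maps from $W^{s,p}_\A(\{\varrho<1/j\})$,
$j=1,2,\dots$, cover $W^{s,p}_\A(\Omega)$. By Baire's theorem, one of them is of
second category. By the open mapping theorem, that restriction map is
surjective and open.
\end{proof}

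\begin{lemma}[A scalar equation]\label{lemS}
Suppose that Assumption~\ref{aC} fails. Let $\theta=\mathrm i$ if
Assumption~\ref{aR} holds, and $\theta=0$ otherwise. After a real linear change
of coordinates, there are a vector $a\in\V\otimes\C$, an integer $l\ge1$ and
homogeneous polynomial row vectors $\ell(\xi')$ and $h(\xi')$ such that
\begin{align}\label{smith}
A(\theta,1,0)\,a&=0, &
\ell(\xi')A(\xi',0)&=(\xi_1-\theta\xi_2)^l\,h(\xi'), &
h(\theta,1)\,a&\ne0.
\end{align}
\end{lemma}

\begin{proof}
A nonzero minor cannot vanish on all of $\R^n$, so the maximal rank of $A$ on
$\C^n$ is attained at a real point. If $\theta=0$, we choose coordinates in
which the rank is maximal at $e_1$ and smaller at $e_2$. If $\theta=\mathrm i$,
let $\zeta\ne0$ be a point of smaller rank. It is not a complex multiple of a
real vector, so we can choose coordinates with $\zeta=\mathrm ie_1+e_2$. Again
the rank is maximal at $e_1$.

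In both cases, $M(z)\coloneqq A(z,1,0)$ has maximal rank for large $z$, since
$z^{-k}M(z)\to A(e_1)$, and it has smaller rank at $z=\theta$. By the Smith
normal form, $GM=\Delta H$, where $G$ and $H$ are invertible over $\C[z]$ and
$\Delta$ is diagonal. Some nonzero entry $\Delta_{jj}$ must vanish at $\theta$,
say $\Delta_{jj}=(z-\theta)^lc(z)$ with $l\ge1$ and $c(\theta)\ne0$. Let
$a=H(\theta)^{-1}e_j$, let $\ell$ be row $j$ of $G$, and let $h$ be row $j$ of
$cH$. Then $M(\theta)a=0$, $\ell M=(z-\theta)^lh$ and $h(\theta)a=c(\theta)$. We
set $z=\xi_1/\xi_2$ and multiply by a high power of $\xi_2$ to obtain
\eqref{smith}.
\end{proof}

\begin{theorem}[Failure of extension]\label{thmN}
If Assumption~\ref{aC} fails, then there is a bounded Lipschitz domain that has
the $(s,p)$-extension property for no pair $(s,p)$. If in addition
Assumption~\ref{aR} holds, the unit ball is such a domain.
\end{theorem}

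\begin{proof}
We use the coordinates of Lemma~\ref{lemS}. For each value of $\theta$, we
choose a domain $\Omega$, an open set $\Gamma\subset\R^2$, an exponent $\mu<1$
and a profile $G(y')$. For $t=2,4,8,\dots$, we write
$\Theta_t(x)=(tx',t^\mu x'')$.

\emph{The case $\theta=\mathrm i$.} Let $\Omega$ be the unit ball, which is an
ellipsoid in the new coordinates. We translate it so that $x_2$ attains its
maximum over $\overline\Omega$ at the origin. Then, for some $c_1,c_2>0$,
\begin{align*}
\{x_2<-c_1|x|^2\}\subset\Omega\subset\{x_2<-c_2|x|^2\}.
\end{align*}
Let $\mu=1/2$, $\Gamma=\{y_2<-nc_1\}$, and
\begin{align*}
G(y')&=g(\mathrm iy_1+y_2)\,a, & g(z)&=(z-1)^{-n-1}.
\end{align*}
The sets $\Theta_t\Omega$ lie in $\{y_2<-c_2|y''|^2\}$. On this set, $G$ and its
derivatives are bounded. They are also integrable, because
$(1+|y'|)^{-n-1}|y_2|^{(n-2)/2}$ is integrable on $\R^2$.

\emph{The case $\theta=0$.} We use a boundary with teeth at all scales. Let
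\begin{align*}
\varphi(y_1)&=\dist\big(y_1,\{2^j:j\in\mathbb Z\}\big), &
\Gamma&=\{y_2<\varphi(y_1)\}.
\end{align*}
The function $\varphi$ is Lipschitz, $\varphi(y_1)=|y_1|$ for $y_1\le0$, and
$2\Gamma=\Gamma$. Let $\mu=0$ and
\begin{align*}
\Omega=\{|x_1|<1,\ -1<x_2<\varphi(x_1)\}\times Q,
\end{align*}
which is a bounded Lipschitz domain with $\Theta_t\Omega\subset\Gamma\times Q$.
Take a nonzero $g\in C_c^\infty(0,1/2)$. Set $G(y')=g(y_2)\,a$ if $1<y_1<2$, and
$G(y')=0$ otherwise. Since $\varphi(1)=\varphi(2)=0$, the field $G$ is smooth in
$\Gamma$. It has bounded support and bounded derivatives there.

\emph{Rescaling.} In both cases, $u_t(x)\coloneqq G(tx')$ is $\A$-free in
$\Omega$ by the first identity in \eqref{smith}, and
\begin{align*}
\|u_t\|_{W^{s,p}(\Omega)}\le Ct^s(\det\Theta_t)^{-1/p}.
\end{align*}
Suppose that $\Omega$ has the $(s,p)$-extension property, and let $\tilde u_t$
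be the extensions to $\Omega'$ from Lemma~\ref{lemU}. The fields
$v_t\coloneqq t^{-s}(\partial_2^s\tilde u_t)\circ\Theta_t^{-1}$ satisfy
\begin{align*}
\|v_t\|_{L^p(\Theta_t\Omega')}&\le C, &
A(\partial',t^{\mu-1}\partial'')v_t&=0\ \text{ in }\Theta_t\Omega', &
v_t&=\partial_2^sG\ \text{ in }\Theta_t\Omega.
\end{align*}
Every compact subset of $\R^2\times Q$ lies in $\Theta_t\Omega'$ for large $t$,
and every compact subset of $\Gamma\times Q$ lies in $\Theta_t\Omega$ for large
$t$. The $v_t$ are bounded in $L^1_{\mathrm{loc}}$, so a subsequence converges
in distributions on $\R^2\times Q$. We test the limit in $y''$ with a function
in $C_c^\infty(Q)$ of integral one. This gives a distribution $v$ on $\R^2$ with
$A(\partial',0)v=0$, and $v=\partial_2^sG$ in $\Gamma$. By \eqref{smith}, the
scalar distribution $w\coloneqq h(\partial')v$ satisfies
\begin{align}\label{scalar}
(\partial_1-\theta\partial_2)^lw&=0\ \text{ in }\R^2, &
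w&=h(\partial')\partial_2^sG\ \text{ in }\Gamma.
\end{align}
Let $j=s+\deg h$ and $c=h(\theta,1)a\ne0$.

If $\theta=\mathrm i$, the equation in \eqref{scalar} is elliptic, so $w$ is
real analytic on $\R^2$. It equals $c\,g^{(j)}(\mathrm iy_1+y_2)$ in $\Gamma$,
and hence in $\R^2\setminus\{(0,1)\}$. This is impossible, since $g^{(j)}$ has a
pole at $z=1$.

If $\theta=0$, we test $w$ in $y_2$ with $\lambda\in C_c^\infty(0,1/2)$. By
\eqref{scalar}, the result is a polynomial in $y_1$. It vanishes for $y_1<-1$,
and it equals $c\int g^{(j)}\lambda$ near $y_1=3/2$. As $\lambda$ is arbitrary,
$g^{(j)}=0$. This is impossible for a nonzero function of compact support.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{remark}[Particular domains]
Without Assumption~\ref{aR}, the ball alone does not decide the matter. For the
scalar operator $\A=\partial_1$, a bounded $\A$-free field on the ball is a
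function of $x_2,\dots,x_n$, and we can extend that function by zero. The ball
thus has the $(0,\infty)$-extension property, although the rank is not
constant. We do not classify the individual domains on which such exceptions
occur.
\end{remark}

\section{Verification for specific constraints}\label{sec5}

Theorem~\ref{main} reduces the extension problem to linear algebra, which we
carry out in three examples.

\begin{example}[Stresses, strains and bending moments]
Consider the divergence and the double divergence of symmetric matrix fields,
and the Saint-Venant operator
\begin{align*}
(\A u)_{ijkl}=\partial_i\partial_ku_{jl}+\partial_j\partial_lu_{ik}
-\partial_i\partial_lu_{jk}-\partial_j\partial_ku_{il}.
\end{align*}
Their symbols are formed from tensor products and contractions without a
metric, so they are equivariant under $\mathrm{GL}_n(\C)$. This group acts
transitively on $\C^n\setminus\{0\}$, and Assumption~\ref{aC} follows. In every
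dimension, equilibrated symmetric stresses, equilibrated bending moments and
compatible strains can therefore be extended in all spaces $W^{s,p}$, including
$L^1$ and $L^\infty$. The same argument covers the exterior derivative, for
which we refer to \cite{GSext,HLZ,Licht}.
\end{example}

\begin{example}[Transverse traceless tensors]
Let $\A$ be the divergence on trace-free symmetric matrices. A vector $w$ lies
in the kernel of the transposed symbol if $w\otimes\xi+\xi\otimes w=cI$ for some
$c$. The left-hand side has rank at most two. For $n\ge3$ this forces $c=0$,
and then $w=0$, so Assumption~\ref{aC} holds. For $n=2$ the symbol is a square
matrix with determinant $\xi_1^2+\xi_2^2$, so only Assumption~\ref{aR} holds.
Transverse traceless tensors thus extend from all Lipschitz domains exactly
when $n\ge3$.
\end{example}

\begin{example}[An underdetermined constraint without extension]
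For $u:\R^4\to\C^2$, regarded as a field with four real components, let
\begin{align*}
\A u=(\partial_1+\mathrm i\partial_2)u_2-(\partial_3+\mathrm i\partial_4)u_1.
\end{align*}
The $\A$-free fields are the $\bar\partial$-closed $(0,1)$-forms on $\C^2$, and
many of them have compact support. The complexified symbol is the direct sum of
the two rows $(-(\xi_3\pm\mathrm i\xi_4),\ \xi_1\pm\mathrm i\xi_2)$. It has rank
two for real $\xi\ne0$ and rank one at $\xi=(1,\mathrm i,0,0)$. By
Theorem~\ref{thmN}, the ball has the $(s,p)$-extension property for no pair
$(s,p)$.
\end{example}

\end{document}
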